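\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\wa}{w_{\mathrm{ads}}}

\title{Self-avoiding walks localise at every attractive permeable interface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study self-avoiding walks on the hypercubic lattice near a permeable interface. Vertices in the interface have weight $w$, vertices below it have weight $b$, and a force may act on the endpoint. When the two solvents are equivalent we prove that the localisation transition is at $w_c=1$ in every dimension $d\ge2$. This is a long-standing conjecture, and in the physical dimension $d=3$ the known displacement bounds are too weak for the existing reduction of the problem. The proof uses a transfer matrix of irreducible bridges, and the only displacement estimate it needs is qualitative sub-ballisticity. On the square lattice we also determine how localisation turns into adsorption when one solvent is strongly preferred. If $\wa$ is the adsorption point of an impermeable surface, then $w_c(b)=\wa-\Theta(b^2)$ as $b\to0$ and $w_c(b)=\wa b-\Theta(1/b)$ as $b\to\infty$. This proves and sharpens features of the phase diagram that Bradly, Beaton and Owczarek observed by simulation.
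\end{abstract}

\section{Introduction}

A long polymer tethered to an attractive surface either stays near the surface or escapes into the solvent. For self-avoiding walks (SAWs), the rigorous study of this transition goes back to Hammersley, Torrie and Whittington \cite{HTW}. They showed that an impermeable surface adsorbs the walk only when the weight $w$ of a contact exceeds a threshold $\wa>1$. A permeable interface, such as the boundary between two liquids, is expected to localise the walk for every $w>1$ \cite{Madras,VW}. A proof was announced in the preprint \cite{Beaton14}, but the later papers \cite{BBO,Madras} treat the statement as unproved, and we use nothing from that preprint.

Madras \cite{Madras} showed that $w_c=1$ would follow if at least a polynomially small fraction of $n$-step bridges had span at most $n/\log^2n$. Duminil-Copin and Hammond \cite{DCH} proved that the span is $o(n)$. Arik\"ok, Panagiotis, Pischke and Powell \cite{APPP} improved this to $n/\exp(c\log^*n)$, where $\log^*$ is the iterated logarithm. On the square lattice Lu \cite{Lu} recently obtained $n\exp(-c\sqrt{\log n})$ by a planar argument, and together with the criterion of Madras this gives $w_c=1$ for $d=2$. For $d\ge5$ the walk is known to be diffusive \cite{HS}. For $d=3$ and $d=4$ the best bound we know of is that of \cite{APPP}, which is far from the criterion.

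The two sides of the interface may also hold different solvents, and the polymer may be pulled from one end. These effects have been treated exactly for directed walks \cite{OW}, and there are rigorous results for self-avoiding random copolymers between two solvents \cite{MW}. Bradly, Beaton and Owczarek \cite{BBO} mapped the phase diagrams of the square-lattice SAW by Monte Carlo simulation, with a weight $b$ for vertices below the interface. Their data suggest that the localisation boundary meets the axis $b=0$ at $\wa$, and does so at a right angle. For large $w$ they estimated the other branch of the boundary as $b\approx0.54\,w$, and argued that its true slope should be $1/\wa$. They also found that finite-size effects obscure the transition at $b=1$, in two dimensions and above.

Here we treat these questions rigorously. Section \ref{sec:model} defines the model and collects the results that we use. In section \ref{sec:interface} we prove that $w_c=1$ in all dimensions $d\ge2$ (theorem \ref{thm:main}), without passing through the criterion of Madras. Section \ref{sec:pulled} gives the resulting phase diagrams for a pulled endpoint. In section \ref{sec:bisolvent} we find the limits of the two-solvent boundary on the square lattice and the exact order of the corrections (theorem \ref{thm:bisolvent}). Section \ref{sec:conc} summarises the results and what remains open.

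\section{General model}\label{sec:model}

We work on $\mathbb Z^d$ with $d\ge2$ and call the coordinate $x_d$ the height. \emph{Level} $j$ is the hyperplane $x_d=j$, and the interface is level $0$. Let $c_n$ be the number of $n$-step SAWs $\gamma=(\gamma_0,\dots,\gamma_n)$ from the origin, and let $\mu=\lim c_n^{1/n}$. We write $|\gamma|=n$. Among $\gamma_1,\dots,\gamma_n$, let $v$ vertices lie below the interface and $m$ lie in it. The latter are called \emph{contacts}. Put $h=\max(0,x_d(\gamma_n))$. Following \cite{BBO}, the partition function and free energy are
\begin{equation}
Z_n(b,w,y)=\sum_{|\gamma|=n}b^vw^my^h,\qquad f(b,w,y)=\lim_{n\to\infty}\frac1n\log Z_n(b,w,y),
\end{equation}
for $b\ge0$ and $w,y>0$. With the convention $0^0=1$, the case $b=0$ is an impermeable surface.

\subsection{Bridges}

A \emph{bridge} is a SAW with $x_1(\gamma_0)<x_1(\gamma_i)\le x_1(\gamma_n)$ for $1\le i\le n$. Thus our bridges run parallel to the interface, and their first step is $e_1$. A bridge of positive length is \emph{irreducible} if it is not a concatenation of two shorter bridges. Every bridge factorises uniquely into irreducible ones. We use four known facts.

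\begin{itemize}
\item[(F1)] \emph{Unfolding} \cite{HTW,HW,MS}. There is a constant $C_0$ and, for each $n$, an at most $e^{C_0\sqrt n}$-to-one map from $n$-step SAWs to $(n+1)$-step bridges. It adds an initial step $e_1$ and otherwise only changes the signs of steps $\pm e_1$. Moreover $\sum_{k\le n}c_k\mu^{-k}\le e^{C_0\sqrt n}$.

\item[(F2)] \emph{Kesten's relation} \cite{Kesten}. The weights $\mu^{-|\gamma|}$ of the irreducible bridges from the origin sum to $1$. We write $\Prob$ and $\E$ for this probability measure and its expectation.

\item[(F3)] \emph{Sub-ballisticity} \cite[theorems 1.1 and 2.5]{DCH}. For each $\delta>0$, the fraction of $n$-step SAWs that reach distance $\delta n$ from the origin decays exponentially in $n$. Also $\E|\gamma|=\infty$.

\item[(F4)] \emph{Half-space walks.} The number of $n$-step SAWs from the origin that stay in $x_d\ge0$ and end in the interface is $\mu^{n+o(n)}$ \cite{HTW}. The limit $\lambda(y)=f(0,1,y)$ exists, is convex in $\log y$, and equals $\log\mu$ for $y\le1$ \cite{JW}. It exceeds $\log\mu$ for $y>1$ \cite{Beaton15}.
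\end{itemize}

\subsection{Free energy}

Let $\cL$ be the set of bridges of positive length that start at the origin and end in the interface. Let $L_n(b,w)$ be the sum of $b^vw^m$ over its $n$-step members. Concatenation gives $L_{n+k}\ge L_nL_k$, and the straight walk gives $L_n\ge w^n$. Hence
\begin{equation}\label{eq:kappa}
\kappa(b,w)=\lim_{n\to\infty}\frac1n\log L_n(b,w)=\sup_n\frac1n\log L_n(b,w)
\end{equation}
exists. It is non-decreasing in both arguments and convex in $(\log b,\log w)$. The generating function $G(b,w,z)=\sum_nL_n(b,w)z^n$ has radius of convergence $e^{-\kappa(b,w)}$. Reflection in the interface gives, for $b>0$,
\begin{equation}\label{eq:sym}
\kappa(b,w)=\log b+\kappa(1/b,w/b).
\end{equation}

The next statement is routine and follows the treatment of an impermeable surface in \cite{JW}.

\begin{proposition}\label{prop:f}
We have $\kappa(b,w)\ge\log\mu+\log\max(1,b)$. The free energy exists and
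\[
f(b,w,y)=\max\{\kappa(b,w),\lambda(y)\}.
\]
\end{proposition}

\begin{proof}
By (F1) and (F4), $\kappa(0,1)=\log\mu$. Adding the steps $e_1,e_d$ before a half-space member of $\cL$ and $e_1,-e_d$ after it shows that $L_{n+4}(b,w)\ge w^2L_n(0,1)$. So $\kappa\ge\log\mu$, and \eqref{eq:sym} completes the first claim.

Clearly $Z_n\ge L_n$. Walks that step up and never return give $Z_n(b,w,y)\ge yZ_{n-1}(0,1,y)$. For the upper bound, cut a walk at the time $k$ of its last visit to the interface. Unfolding preserves heights, so the first parts have total weight at most $w^{-1}e^{C_0\sqrt k+(k+1)\kappa}$. The second parts have total weight at most $Z_{n-k}(0,1,y)+b^{n-k}c_{n-k}$. Summing over $k$ and using $b\mu\le e^\kappa$ proves the formula.
\end{proof}

The lower bounds use only walks that end in or above the interface, so imposing that restriction does not change $f$. We define the localisation point by
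\[
w_c(b)=\sup\{w:\kappa(b,w)=\log\mu+\log\max(1,b)\}.
\]
Then $w_c(0)=\wa$. For $b\le1$ we have $1\le w_c(b)\le\mu$, because $\kappa(b,1)\le\log\mu$ and $\kappa\ge\log w$.

\section{Interacting interface}\label{sec:interface}

The first case has equivalent solvents and no force.

\begin{theorem}\label{thm:main}
In every dimension $d\ge2$ we have $f(1,w,1)>\log\mu$ for all $w>1$. That is, $w_c(1)=1$.
\end{theorem}

By convexity it follows that $\liminf\langle m\rangle/n>0$ for every $w>1$.

Throughout this section we fix $w>1$ and suppose, for a contradiction, that $\kappa(1,w)=\log\mu$. For an irreducible bridge $\gamma$ from the origin, let $N$ be its length, $Y$ the height of its endpoint and $W$ the number of levels that it visits. Let $\ell(k)$ be the number of the vertices $\gamma_1,\dots,\gamma_N$ in level $k$. Since $\gamma_0$ and $\gamma_1$ have the same height, exactly $W$ of the numbers $\ell(k)$ are positive, and $|Y|<W\le N$. By Jensen's inequality,
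\begin{equation}\label{eq:Phi}
\Phi:=\sum_k\bigl(w^{\ell(k)}-1\bigr)\ \ge\ W\bigl(w^{N/W}-1\bigr)\ \ge\ N\log w.
\end{equation}
The proof concerns the tail
\[
t(R)=\Prob(W>R).
\]
It is positive for every $R$ and tends to zero by (F2). We show first that, in the absence of localisation, $t$ can fall appreciably only at scales where irreducible bridges are nearly ballistic. We then show that such bridges are very rare if $t$ falls slowly. Together these two statements prevent $t$ from tending to zero.

\subsection{Transfer matrix}

The following lemma adapts the variational argument by which a weak attractive potential binds a particle in one dimension.

\begin{lemma}\label{lem:transfer}
If $\kappa(1,w)=\log\mu$, then for every integer $R\ge1$,
\[
\E[\Phi;\,W\le R]\le\E[\min(W,2R)].
\]
\end{lemma}

\begin{proof}
Let $\Lambda=\{i\in\mathbb Z:|i|<R\}$. For $M\ge1$ define a matrix indexed by $\Lambda$,
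\[
T_M(i,j)=\E\bigl[w^{\ell(-i)};\ Y=j-i,\ N\le M\bigr].
\]
This is the sum of $\mu^{-N}w^m$ over irreducible bridges of length at most $M$ that go from a given vertex at height $i$ to height $j$.

The matrix is symmetric. To see this, let $H=x_1(\gamma_N)$. Read $\gamma_1,\dots,\gamma_N$ backwards, reflect in the hyperplane $x_1=(H+1)/2$, and add an initial step $e_1$. Up to translation parallel to the interface, this is an involution on bridges. It preserves the length and the number of contacts, and it exchanges the initial and final heights. It also preserves irreducibility, which says that each hyperplane $x_1=k+\frac12$ with $1\le k<H$ is crossed more than once.

By unique factorisation, $T_M^k(i,i)$ is a sum of $\mu^{-|\gamma|}w^m$ over distinct bridges of length at most $kM$ from height $i$ to height $i$. Attaching a fixed bridge of length $|i|+1\le R$ at each end turns these into members of $\cL$. Our assumption and \eqref{eq:kappa} give $L_n(1,w)\le\mu^n$, so
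\[
T_M^k(i,i)\le\mu^{2R}(kM+2R).
\]
The trace of $T_M^{2k}$ therefore grows at most linearly in $k$, and every eigenvalue of $T_M$ lies in $[-1,1]$. Testing against the constant vector gives $\sum_{i,j}T_M(i,j)\le|\Lambda|$. Letting $M\to\infty$,
\begin{equation}\label{eq:test}
\E\sum_{i\,:\ i,\,i+Y\in\Lambda}w^{\ell(-i)}\le|\Lambda|.
\end{equation}
The sum has $|\Lambda|-\min(|Y|,|\Lambda|)$ terms, each at least $1$. If $W\le R$ and $\ell(-i)>0$, then the bridge visits the levels $0$, $Y$ and $-i$, so both $i$ and $i+Y$ lie in $\Lambda$. The sum in \eqref{eq:test} is thus at least
\[
|\Lambda|-\min(|Y|,|\Lambda|)+\Phi\,\mathbf 1_{\{W\le R\}}.
\]
The lemma follows since $|Y|<W$ and $|\Lambda|<2R$.
\end{proof}

\subsection{Walks of large span}

For an integer $K\ge1$, let $\rho_n(K)$ be $\mu^{-n}$ times the number of $n$-step SAWs from the origin that visit at least $n/K$ levels. Then
\begin{equation}\label{eq:rho}
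\Prob(N=n,\ N\le KW)\le\rho_n(K).
\end{equation}
For fixed $K$, (F1) and (F3) show that $\rho_n(K)$ decays exponentially in $n$. We need a bound that allows $K$ to grow when $t$ decays slowly. On the honeycomb lattice, Krachun and Panagiotis \cite{KP} deduced a displacement bound from the decay of bridge weights, using an estimate special to that lattice. The next lemma is in the same spirit but holds on $\mathbb Z^d$. It does not use our assumption on $w$.

\begin{lemma}\label{lem:span}
Let $V(n)=2\mu/t(n+1)$. There is an $n_0$, depending only on $d$, such that for all $n\ge n_0$ and all integers $K\ge1$,
\[
V(n)^{16K}\le n^{1/4}\quad\Longrightarrow\quad\rho_n(K)\le e^{-\sqrt n}.
\]
\end{lemma}

\begin{proof}
In this proof every walk $\eta$ has weight $\mu^{-|\eta|}$ and is counted up to translation. Each irreducible factor of a bridge of length at most $n+1$ has $W\le n+1$. So these bridges have total weight at most
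\[
\sum_{k\ge0}\Prob(W\le n+1)^k=\frac1{t(n+1)}.
\]
Call a SAW, possibly of length zero, a \emph{branch} if all its heights lie weakly between those of its endpoints. Adding an initial vertical step turns a branch into a bridge in direction $e_d$ or $-e_d$. By lattice symmetry, the branches of length at most $n$ have total weight at most $V(n)$.

Now let $\eta$ be a SAW of length $k$ with at most $4K$ vertices in its initial level and at most $4K$ in its final level. We claim that $\eta$ is a concatenation of at most $16K$ branches. We use the decomposition of Hammersley and Welsh \cite{HW}. Let $s_0$ be a time at which $\eta$ has maximal height. Let $s_1$ be the last time at which the minimal height over $[s_0,k]$ is attained, let $s_2$ be the last time at which the maximal height over $[s_1,k]$ is attained, and continue alternately. The times increase strictly until they reach $k$, where we stop. Each $\eta[s_{i-1},s_i]$ is a branch and visits every level visited by $\eta[s_{i-1},k]$, including the final one. A vertex belongs to at most two of these branches, so there are at most $8K$ of them. The same argument applied backwards from $s_0$ proves the claim. Padding with branches of length zero, we find that all such $\eta$ of length at most $n$ have total weight at most $V(n)^{16K}\le n^{1/4}$.

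Take a walk counted by $\rho_n(K)$. At most $(n+1)/4K\le n/2K$ levels contain more than $4K$ of its vertices. Hence at least $n/2K$ of its vertices lie in levels containing at most $4K$ vertices. Mark $r=\lceil\sqrt n\rceil$ of them. Since $V(n)>e$, the hypothesis implies $4K\le\log n$. So for large $n$ the number of markings is at least
\[
\binom{\lceil n/2K\rceil}{r}\ge\Bigl(\frac n{2Kr}\Bigr)^r\ge\Bigl(\frac{\sqrt n}{\log n}\Bigr)^r.
\]
Cutting at the marks gives $r+1$ pieces, which determine the marked walk. The $r-1$ inner pieces are of the type considered in the previous paragraph, and the two outer pieces are bounded by (F1). Therefore
\[
\Bigl(\frac{\sqrt n}{\log n}\Bigr)^r\rho_n(K)\le e^{2C_0\sqrt n}\,n^{(r-1)/4}.
\]
It follows that $\rho_n(K)\le(e^{2C_0}n^{-1/4}\log n)^r$, which is at most $e^{-\sqrt n}$ for large $n$.
\end{proof}

\subsection{Location of the transition}

\begin{proof}[Proof of theorem \ref{thm:main}]
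We continue to suppose that $\kappa(1,w)=\log\mu$.

\emph{Step 1.} By \eqref{eq:Phi}, $W\le\Phi/2$ unless $W>\frac12N\log w$. With $K_0=\lceil2/\log w\rceil$, inequality \eqref{eq:rho} gives
\[
C_1:=\E[W;\,W>\tfrac12N\log w]\le\sum_nn\rho_n(K_0)<\infty.
\]
Lemma \ref{lem:transfer} shows that $\E[\Phi;W\le R]$ is finite and that
\[
\E[\Phi;W\le R]\le\E[W;W\le R]+2Rt(R)\le\tfrac12\E[\Phi;W\le R]+C_1+2Rt(R).
\]
Thus $\E[\Phi;W\le R]\le2C_1+4Rt(R)$. The left side tends to infinity with $R$, because $\Phi\ge N\log w$ and $\E N=\infty$. Hence, for all large $R$,
\begin{equation}\label{eq:key}
\E[\Phi;W\le R]\le8Rt(R)\qquad\text{and}\qquad t(R)\ge1/R.
\end{equation}

\emph{Step 2.} Put $a_j=-\log t(2^j)$, so that $a_j$ increases to infinity. Split the event $\{2^j<W\le2^{j+1}\}$ according to whether $N>KW$. If $N>KW$ then $\Phi\ge2^j(w^K-1)$, so by \eqref{eq:key} this part has probability at most $16\,t(2^{j+1})/(w^K-1)$. On the other part $2^j<N\le K2^{j+1}$, and \eqref{eq:rho} applies. Dividing by $t(2^{j+1})\ge2^{-j-1}$, we obtain
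\begin{equation}\label{eq:rec}
a_{j+1}-a_j\le\frac{t(2^j)-t(2^{j+1})}{t(2^{j+1})}\le\frac{16}{w^K-1}+2^{j+1}\sum_{2^j<n\le K2^{j+1}}\rho_n(K).
\end{equation}
This holds for all $K\ge1$ once $j$ exceeds a threshold that does not depend on $K$. For fixed $K$ the last term tends to zero as $j\to\infty$. Since $K$ is arbitrary,
\begin{equation}\label{eq:slow}
a_{j+1}-a_j\to0.
\end{equation}

\emph{Step 3.} We now let $K$ grow. Put
\[
u_j=a_j+\log j,\qquad K_j=\Bigl\lfloor\frac j{100u_j}\Bigr\rfloor.
\]
Then $u_j\to\infty$, and $u_j/j\to0$ by \eqref{eq:slow}. Let $j$ be large, so that $j/(200u_j)\le K_j\le j$. If $2^j<n\le K_j2^{j+1}$, then $n+1\le2^{j+i}$ with $i=2+\lceil\log_2j\rceil$. By \eqref{eq:slow} we have $a_{j+i}-a_j=o(\log j)$, and so
\[
\log V(n)\le\log(2\mu)+a_{j+i}\le u_j.
\]
Consequently $16K_j\log V(n)\le0.16\,j\le\frac14\log n$, and lemma \ref{lem:span} applies to every term of the sum in \eqref{eq:rec} with $K=K_j$. The last term of \eqref{eq:rec} is then at most $2^{j+1}\sum_{n>2^j}e^{-\sqrt n}\le j^{-2}$. For the first term we use $w^K-1\ge\frac12(K\log w)^2$. This gives a constant $C_2$ such that, for all large $j$,
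\begin{equation}\label{eq:ode}
a_{j+1}-a_j\le C_2(u_j/j)^2.
\end{equation}

\emph{Step 4.} By \eqref{eq:ode}, for all large $j$,
\[
u_{j+1}-u_j\le\frac{u_j}j\Bigl(\frac1{u_j}+\frac{C_2u_j}j\Bigr)\le\frac{u_j}{4j}.
\]
Hence $u_j=O(j^{1/4})$, and \eqref{eq:ode} now gives $a_{j+1}-a_j=O(j^{-3/2})$. The sequence $a_j$ is therefore bounded, which contradicts $a_j\to\infty$. So $\kappa(1,w)>\log\mu$, and proposition \ref{prop:f} completes the proof.
\end{proof}

\section{Pulled endpoint}\label{sec:pulled}

We next restore the force. By (F4) and convexity, $\lambda$ increases continuously and strictly from $\log\mu$ to infinity on $y\ge1$. So there is a unique $y_c(b,w)\ge1$ with $\lambda(y_c)=\kappa(b,w)$. By proposition \ref{prop:f}, $f=\kappa$ for $y\le y_c$ and $f=\lambda$ for $y\ge y_c$. If $y_c>1$, then $\partial f/\partial\log y$ jumps at $y_c$ from zero to at least $(\kappa-\log\mu)/\log y_c>0$, so the transition is first-order.

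In the pulled--localised case $b=1$, theorem \ref{thm:main} shows that $y_c>1$ exactly when $w>1$. Thus any attraction, however weak, holds the polymer against a positive force. In every dimension $d\ge2$ the three phases meet at $(w,y)=(1,1)$, and the boundaries are
\begin{equation}
\begin{array}{lll}
\text{delocalised--ballistic:}&y=1,&w\le1,\\
\text{delocalised--localised:}&w=1,&y\le1,\\
\text{ballistic--localised (first-order):}&\lambda(y)=\kappa(1,w),&w>1.
\end{array}
\end{equation}

The pulled--bisolvent case $w=1$ needs only proposition \ref{prop:f}. Since $b^v\le\max(1,b)^n$, we have $\kappa(b,1)=\log\mu+\log\max(1,b)$. The boundaries are
\begin{equation}
\begin{array}{lll}
\text{delocalised-above--ballistic:}&y=1,&b\le1,\\
\text{delocalised-above--delocalised-below (first-order):}&b=1,&y\le1,\\
\text{ballistic--delocalised-below (first-order):}&b=e^{\lambda(y)}/\mu,&y>1.
\end{array}
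\end{equation}

\section{Interacting interface and bisolvent}\label{sec:bisolvent}

Finally we set $y=1$ and let both $b$ and $w$ vary. The walk is localised for $w>w_c(b)$. For $w<w_c(b)$ it is delocalised above the interface if $b<1$ and below it if $b>1$.

\begin{theorem}\label{thm:bisolvent}
\textup{(i)} For $d\ge2$, the function $w_c$ is continuous on $(0,\infty)$, with $w_c(1)=1$ and $w_c(b)=b\,w_c(1/b)$.

\textup{(ii)} For $d=2$ there is a constant $C$ such that
\begin{equation}\label{eq:bounds}
\wa-Cb^2\ \le\ w_c(b)\ \le\ \wa\,(1+b^2/\mu^2)^{-1/3}\qquad(0\le b\le1).
\end{equation}
Moreover, $w_c$ is strictly decreasing on $[0,1]$ and strictly increasing on $[1,\infty)$.
\end{theorem}

The main difficulty is the lower bound in \eqref{eq:bounds}. Continuity of the free energy at $b=0$ would not give even $w_c(b)\to\wa$, because rare excursions below the interface might localise the walk with a very small gain in free energy. We compare generating functions directly, first by adding excursions and then by removing them.

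\subsection{Adding excursions}

The upper bound is a weighted form of the argument of \cite{HTW}. Let $\gamma\in\cL$ have $v=0$ and $m$ contacts. The contacts form stretches of consecutive vertices. Each stretch, apart from the first and the last, has at least two vertices. So we can fix at least $(m-2)/3$ vertex-disjoint edges of $\gamma$ that join contacts.

Replace any subset of these edges by three-step detours through level $-1$. The result lies in $\cL$ and determines both $\gamma$ and the subset. Each detour multiplies the weight by $b^2z^2$. Hence
\[
G(b,w,z)\ge\theta^{-2}\,G(0,w\theta,z),\qquad\theta=(1+b^2z^2)^{1/3}.
\]
Suppose that $w(1+b^2/\mu^2)^{1/3}>w'>\wa$. For $z<1/\mu$ close enough to $1/\mu$, we have $w\theta\ge w'$ and $z>e^{-\kappa(0,w')}$. Then $G(b,w,z)=\infty$, so $\kappa(b,w)>\log\mu$. This proves the upper bound in \eqref{eq:bounds}.

\subsection{Removing excursions}

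\begin{lemma}\label{lem:lift}
Let $d=2$ and $A=3\cdot2^{10}$. For $0\le b\le1/(2A)$, $1\le w\le3$ and $0<z\le1$,
\[
G(b,w,z)\le G\bigl(0,\,w(1+2A^2b^2),\,z\bigr).
\]
\end{lemma}

\begin{proof}
We push the part of a walk $\gamma\in\cL$ that lies below the interface into the upper half-plane. This may displace other parts of the walk, but we show that $O(v)$ symbols, attached to contacts of the result, suffice to undo it.

\emph{Cups.} A \emph{run} is a maximal subwalk contained in one level. A run $[p,q]\times\{j\}$ is a \emph{cup} if it contains neither endpoint of $\gamma$ and both edges leaving it go upwards. Its width $q-p$ is then positive. Its \emph{children} are the runs contained in $(p,q)\times\{j+1\}$. These are also cups. Indeed, the endpoints of $\gamma$ have extreme first coordinates, and no edge can go down from a child because the vertices beneath it already have two edges.

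Suppose that a cup has no children. The runs through $(p,j+1)$ and $(q,j+1)$ are distinct, since $\gamma$ has no cycle. So $\gamma$ meets the row $[p,q]\times\{j+1\}$ exactly in two segments, $[p,p']$ and $[q',q]$, with $p\le p'<q'\le q$. To \emph{lift} the cup, replace the subwalk between $(p',j+1)$ and $(q',j+1)$ by the straight segment joining them. The result is a shorter member of $\cL$. Its edge set is the symmetric difference of the old edge set and the boundary of the rectangle $[p,q]\times[j,j+1]$.

To \emph{erase} a general cup, erase its children from left to right and then lift it. By induction on the width, this is well defined, it changes only edges in $[p,q]\times[j,\infty)$, and its only effect on the levels up to $j$ is to delete the cup. In particular, erasing one child leaves the parent and the other children intact.

The cups lifted during an erasure are the given cup and its descendants. Their projections on the $x_1$-axis are nested or disjoint intervals with distinct endpoints. We describe them by a \emph{word} with one letter for each column $p,\dots,q$: an opening bracket at a left end, a closing bracket at a right end, and a dot otherwise. The depth of nesting gives the level. So the word and the position of the outer cup determine all the rectangles used.

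\emph{The map.} While the walk has a vertex below the interface, erase the leftmost run in its lowest level, which is a cup. The length decreases, so the process ends at some $\gamma^*\in\cL$ with $v(\gamma^*)=0$ and $|\gamma^*|\le|\gamma|$.

An \emph{excursion} of $\gamma$ is a maximal subwalk in the negative levels. It projects onto a closed interval of the $x_1$-axis of positive length. Call the connected components of the union of these intervals \emph{blocks}. For a block $J$, let $v_J\ge2$ be the number of vertices of $\gamma$ below the interface in the columns of $J$. Then $J$ contains at most $v_J$ columns. We need four observations.

\begin{itemize}
\item[(a)] Every lift takes place within the columns of one block. This follows by induction: the horizontal edges in negative levels project into blocks, and an erasure stays within the columns of its outer cup.

\item[(b)] Each block contains a contact of $\gamma^*$. The last lift in the block ends the erasure of a cup in a negative level, and it creates an edge one level higher. This edge survives in $\gamma^*$, so it lies in the interface. We call the leftmost contact of $\gamma^*$ in the block its \emph{anchor}.

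\item[(c)] We have $m(\gamma)\le m(\gamma^*)+\sum_Jv_J$, since contacts outside the blocks are unchanged.

\item[(d)] The cups lifted from level $-1$ in $J$ have total width at most $v_J$. Indeed, the number of horizontal edges in $J$ below the interface is initially at most $v_J$. No lift increases this number, and a lift from level $-1$ decreases it by the width of the cup.
\end{itemize}

\emph{Inverting the map.} To the anchor of a block $J$ with $v_J=k$ we attach a record consisting of $k$ and the following data.
\begin{enumerate}
\item The distance from the left end of $J$ to the anchor. There are at most $k\le2^k$ possibilities.
\item The set of columns of $J$ in which an excursion starts. There are at most $2^k$ possibilities.
\item The step that follows each of the $k$ vertices, listed excursion by excursion in order of starting column. There are at most $4^k$ possibilities. An excursion ends when it steps into the interface, so no separators are needed.
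\item A string formed as follows. For each column of $J$ in turn, write the words of all cups erased from level $-1$ whose left end is in that column, and then write a separator. Each word ends at the bracket matching its first letter, so the string can be parsed. A cup of width $s$ uses $s+1\le2s$ letters, so by (d) the string has at most $3k$ letters. Padding with separators leaves at most $4^{3k}$ possibilities.
\end{enumerate}
There are thus at most $2^{10k}$ records for each $k$.

The walk $\gamma^*$, its anchors and their records determine $\gamma$. Items 1--3 give all edges of $\gamma$ that have a vertex below the interface. Lifts from levels below $-1$ do not affect the remaining edges. Every other lift belongs to the erasure of a cup in level $-1$, so its rectangle is given by items 1 and 4. Taking symmetric differences of $\gamma^*$ with these rectangles, in any order, recovers the edges of $\gamma$ in the closed upper half-plane.

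\emph{Weights.} By (c) and the restrictions on $w$ and $z$,
\[
z^{|\gamma|}b^{v(\gamma)}w^{m(\gamma)}\le z^{|\gamma^*|}w^{m(\gamma^*)}\prod_J(3b)^{v_J}.
\]
Each contact of $\gamma^*$ carries at most one record. Summing over the records gives
\[
G(b,w,z)\le\sum_{\gamma^*}z^{|\gamma^*|}w^{m(\gamma^*)}\Bigl(1+\sum_{k\ge2}(Ab)^k\Bigr)^{m(\gamma^*)},
\]
where $\gamma^*$ runs over the members of $\cL$ with $v=0$. For $Ab\le\frac12$ the inner sum is at most $2A^2b^2$.
\end{proof}

\subsection{Phase boundaries}

\begin{proof}[Proof of theorem \ref{thm:bisolvent}]
(i) The symmetry follows from \eqref{eq:sym}, and $w_c(1)=1$ is theorem \ref{thm:main}. Since $\kappa$ is convex and monotone, $g(s)=\log w_c(e^s)$ is concave and non-increasing for $s\le0$. Hence $w_c$ is continuous on $(0,1)$. For $b\le1$ we have $\kappa(b,w)\ge\kappa(1,w)+\log b$. For any $w>1$, theorem \ref{thm:main} therefore gives $1\le w_c(b)\le w$ when $b$ is close enough to $1$. This is continuity at $1$ from the left, and the symmetry gives the rest.

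(ii) The upper bound was proved above. Recall that $\wa\le\mu\le3$ and $w_c\ge1$. Let $b\le1/(2A)$ and put $w=\wa/(1+2A^2b^2)$. If $w\ge1$, lemma \ref{lem:lift} shows that $G(b,w,z)\le G(0,\wa,z)<\infty$ for all $z<1/\mu$, so $w_c(b)\ge w$. If $w<1$ this inequality is trivial. Thus $w_c(b)\ge\wa-6A^2b^2$. For $1/(2A)\le b\le1$ we have $\wa-8A^2b^2\le1\le w_c(b)$. So the lower bound holds with $C=8A^2$.

If the concave, non-increasing function $g$ were constant on an interval, it would be constant everywhere to the left of that interval. By \eqref{eq:bounds} its value there would be $\log\wa$, which the upper bound excludes. Hence $w_c$ is strictly decreasing on $[0,1]$. It follows that $w_c(b)=b\,w_c(1/b)$ is strictly increasing on $[1,\infty)$.
\end{proof}

On the square lattice the three phases therefore meet at $(w,b)=(1,1)$, and $w_c(b)>\max(1,b)$ for every $b\ne1$. Writing $b_c(w)$ for the inverse of $w_c$ on $[1,\infty)$, the boundaries are
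\begin{equation}
\begin{array}{lll}
\text{deloc.-above--deloc.-below:}&b=1,&w\le1,\\
\text{localised--delocalised-above:}&w_c(b)=\wa-\Theta(b^2),&b\to0,\\
\text{localised--delocalised-below:}&b_c(w)=w/\wa+\Theta(1/w),&w\to\infty.
\end{array}
\end{equation}
Here $\Theta(x)$ denotes a quantity that lies between two positive constant multiples of $x$.

The second line shows that the boundary meets the axis $b=0$ at the adsorption point and at a right angle, as the data of \cite{BBO} suggested. The exponent $2$ is the smallest number of vertices in an excursion. A directed walk can make an excursion with one vertex, and its boundary meets the axis at an oblique angle \cite{BBO}. The third line shows that the asymptotic slope is exactly $1/\wa$, which is about $0.564$ according to the estimate of $\wa$ in \cite{BOP}. It also shows that the asymptote passes through the origin.

\section{Conclusion}\label{sec:conc}

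We have proved that a self-avoiding walk on $\mathbb Z^d$ localises at a permeable hyperplane under any attraction, for every $d\ge2$. In particular this settles the three-dimensional problem. The slow drift of the transition towards $w=1$ reported in \cite{BBO} is therefore a finite-size effect. The result fixes the meeting point of the three phases in both the pulled--localised and the localised--bisolvent models. On the square lattice we have also shown that the localisation point converges to the adsorption point when one solvent is strongly preferred, with a correction of order exactly $b^2$.

Some observations of \cite{BBO} remain unproved. We have not shown that the boundary is tangent to the line $b=1$ at $(w,b)=(1,1)$, and we have not determined the crossover exponents. The removal of excursions uses planarity, so the lower bound in \eqref{eq:bounds} is established only for $d=2$. Finally, lemma \ref{lem:transfer} uses the fact that a walk visits every level between its extreme heights, so our argument does not extend to defects of higher codimension.

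\end{document}
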